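\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\typ}[1]{$\mathrm{#1}$}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\numberwithin{equation}{subsection}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{setup}[subsection]{Setup}
\newtheorem{example}[subsection]{Example}

\title{Terminal singularities that lie on no rational threefold}
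\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the analytic type of a single terminal point can force a threefold to be irrational. For large $n$ prime to $3$, the singularity $x^2+y^3+z^5+z^2t^{19}+t^n=0$ lies on a rationally connected threefold, but every uniruled threefold containing it is birational to a birationally rigid del Pezzo fibration of degree $1$. To prove this we classify the extremal contractions passing through a class of \typ{cE_8} points. We then describe the factorial points of this class that lie on rational threefolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{definition}\label{def-occurs}
An analytic germ $(X,P)$ \emph{occurs on} an algebraic variety $V$ if it is isomorphic to the germ of $V$ at some point. It is \emph{factorial} if its ring of holomorphic functions is a unique factorization domain.

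We call a threefold \emph{rigid} if it is birational to a Mori fiber space $X\to Z$ with the following two properties. The generic fiber is a del Pezzo surface of degree $1$, and every birational map from $X$ to a Mori fiber space restricts to an isomorphism of generic fibers. A rigid threefold is not rational, and it is not birational to a conic bundle.
\end{definition}

\subsection{}
The question of which singularities occur on rational varieties goes back to Enriques. Every Du Val singularity does, and Mohan Kumar \cite{MK} studied the local rings that arise in this way. Ciliberto and Greco \cite{CG} showed that arbitrary normal singularities need not; see also \cite{BCO}.

In dimension three the first case to decide is that of terminal singularities. The explicit study of extremal contractions \cite{Mori}, \cite{KM}, \cite{MP08}, \cite{Kawakita} answers local versions of the question. For instance, Mori and Prokhorov \cite{MP11} prove that a $\QQ$-conic bundle germ of type (IA) has no \typ{cD/3} point, whereas each type of index two can appear on such a germ.

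The global question is more delicate, because Gorenstein terminal points are no obstruction to rational connectedness. Each of them occurs on a rationally connected threefold, and those of type \typ{cA} occur on rational ones (Example \ref{ex-rc}). Nevertheless, they can obstruct rationality.

\begin{theorem}\label{th-example}
For all sufficiently large $n$ prime to $3$, the terminal singularity
\[
x^2+y^3+z^5+z^2t^{19}+t^n=0
\]
occurs on no rational threefold. Every uniruled threefold on which it occurs is rigid.
\end{theorem}

Nothing is assumed about the threefold away from this one point. We know of no earlier example of a terminal threefold singularity that forces irrationality. Theorem \ref{th-example} is a special case of a classification, for which we need some notation.

\begin{definition}\label{def-deep}
Give $x,y,z$ the weights $15,10,6$. Among the nine monomials $z^i$ ($0\le i\le3$) and $yz^i$ ($0\le i\le4$), let $m_d$ be the one of weight $30-d$. Thus $d\in\{-4,2,8,12,14,18,20,24,30\}$. Let $\KK$ be the fraction field of $\CC\{t\}$. To a collection $\phi=(\phi_d)$ of elements of $\KK$ we attach the equation
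\begin{equation}\label{eq-normal}
x^2+y^3+z^5+\sum_d\phi_d(t)\,m_d=0 .
\end{equation}
Homogenizing it with $\deg(u,z,y,x)=(1,1,2,3)$ gives a sextic surface $S_\phi\subset\PP(1,1,2,3)$ over $\KK$. The \emph{twists} of $\phi$ are
\[
\phi^{[k]}:=(t^{kd}\phi_d),\qquad k\in\ZZ .
\]
They all define isomorphic surfaces.

We call $\phi$ a \emph{normal equation} if all $\phi_d$ are holomorphic and $\phi_d(0)=0$ for $d>0$. Then \eqref{eq-normal} defines a threefold germ at the origin. The \emph{depth} of $\phi$ is
\[
s(\phi):=\min_{d>0}\ (\ord\phi_d)/d .
\]
An isolated singularity is \emph{deep} if it has a normal equation of depth $>1$. Deep points are of type \typ{cE_8}, so they are terminal.

On the weighted blowup of a deep point with weights $(15,10,6,1)$, the origin of the $t$-chart has the normal equation $\phi^{[-1]}$. We call it the \emph{successor} of the deep point. It does not depend on the choice of $\phi$ (Corollary \ref{cor-successor}).
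\end{definition}

Our local result lists the extremal contractions through a deep point.

\begin{theorem}\label{th-local}
Let $X$ be a projective $\QQ$-factorial terminal threefold and let $f\colon X\to Z$ be the contraction of a $K_X$-negative extremal ray. Suppose that a deep point $P\in X$ lies on a contracted curve. Then one of the following holds.
\begin{enumerate}
\item $Z$ is a point.
\item The point $f(P)$ is deep, $f$ is its weighted blowup with weights $(15,10,6,1)$, and $P$ is its successor.
\item $f$ is a del Pezzo fibration of degree $1$. If $t$ is a local coordinate on $Z$ at $f(P)$, then $(X,P)$ has a normal equation $\phi$ such that $S_\phi$ is isomorphic over $\KK$ to the generic fiber of $f$.
\end{enumerate}
\end{theorem}

In particular, a deep point lies neither on a flipping curve nor on a conic bundle, and the minimal model program can only make it deeper. This leads to the global statements. We write $\mu$ for the Milnor number.

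\begin{theorem}\label{th-global}
There is a constant $N_0$ with the following property. Let $(X,P)$ be a factorial deep point with $\mu>N_0$, and let $V$ be a uniruled threefold. Then the following are equivalent.
\begin{enumerate}
\item $(X,P)$ occurs on a threefold birational to $V$.
\item $V$ is birational to a Mori fiber space over a curve $Z$ whose generic fiber $S$ is a del Pezzo surface of degree $1$, and $S_\KK\simeq S_\phi$ for some local coordinate $t$ at some point of $Z$ and some normal equation $\phi$ of $(X,P)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th-bounded}
There is a constant $N$ with the following property. Let $(X,P)$ be a factorial deep point that occurs on a rational threefold or, more generally, on a uniruled threefold that is not rigid. Then:
\begin{enumerate}
\item $(X,P)$ has a normal equation $\psi^{[k]}$, where $k\in\ZZ$ and each $\psi_d\in\KK$ satisfies a nontrivial polynomial relation $\Phi_d(t,\psi_d)=0$ of degree at most $N$;
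\item $\mu\le240\,s(\phi)+N$ for every normal equation $\phi$ of $(X,P)$.
\end{enumerate}
\end{theorem}

Thus the factorial deep points on rational threefolds have boundedly many moduli. It follows that the obstruction is present for general members of many equisingular families.

\begin{corollary}\label{cor-brieskorn}
For $n>30$, consider the $\mu$-constant family $\mathcal F_n$ of terminal singularities
\[
x^2+y^3+z^5+t^n+\sum_{0<d<30}\ \sum_{dn/30<j\le n-2}c_{d,j}\,t^jm_d=0,\qquad c_{d,j}\in\CC .
\]
\begin{enumerate}
\item The member with all $c_{d,j}=0$ occurs on a rational threefold.
\item If $30\mid n$, then every member occurs on a rational threefold.
\item If $30\nmid n$ and $n$ is large, then a general member occurs on no rational threefold.
\end{enumerate}
\end{corollary}

There is also a statement in which no singular variety appears.

\begin{corollary}\label{cor-link}
There is a compact strictly pseudoconvex real hypersurface $M$ in a smooth projective rationally connected threefold such that no neighborhood of $M$ is biholomorphic to an open subset of a smooth projective rational threefold.
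\end{corollary}

\begin{remark}
The proof of Theorem \ref{th-local} uses Mori's numerical invariants of a curve on a terminal threefold \cite[\S2]{Mori} and Kawakita's general elephant theorem \cite{Kawakita}. Multiplier ideals allow us to apply Mori's invariants to two-dimensional fibers as well. The blowup with weights $(15,10,6,1)$ is well known; see for example \cite{Chen}. That sufficiently twisted del Pezzo fibrations are birationally rigid goes back to Pukhlikov \cite{Pukhlikov}. The form we need, Proposition \ref{prop-bounded}, is a variant of a result of Choi and Shokurov \cite[Cor.~6.4]{CS}.

The constants $N_0$ and $N$ come from the boundedness of Fano threefolds, and we do not compute them. We do not treat points of types \typ{cD}, \typ{cE_6} and \typ{cE_7}.
\end{remark}

\subsection{Conventions}
The ground field is $\CC$. Germs are analytic. Mori fiber spaces are projective, $\QQ$-factorial and terminal. Root lattices are negative definite.

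\section{Preliminaries}

\subsection{Facts about \typ{E_8}}\label{facts}
We refer to \cite{Slodowy} and \cite{AGV} for the following.

(a) The second homology of the Milnor fiber of a Du Val singularity is the corresponding root lattice. The lattice $E_8$ is even and unimodular.

(b) Equation \eqref{eq-normal}, with $\phi_{-4}=0$ and the other $\phi_d$ regarded as parameters, is the semiuniversal deformation of \typ{E_8}. Hence, if a function $t$ on a threefold germ cuts out an \typ{E_8} singularity, the germ has a normal equation with this $t$ and with $\phi_{-4}=0$. The base of the deformation is the quotient $\mathfrak h/W$ of the Cartan algebra by the Weyl group. Its discriminant $\Delta$ is homogeneous of degree $240$ when $\deg\phi_d=d$. The singular points of the noncentral fibers have Milnor number at most $7$.

(c) The weights of $x,y,z$ define a valuation $\nu$ on the local ring of \typ{E_8}. Its values are $0,6,10,12,15,16,18,\dots$, and its graded pieces of degree $<30$ have dimension at most one. On the cover $\CC^2$ of degree $120$, a function $g$ has multiplicity $2\nu(g)$. So two functions without common factor have local intersection number
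\begin{equation}\label{eq-int}
(\dv g\cdot\dv g')\ \ge\ \nu(g)\,\nu(g')/30 .
\end{equation}

We also use that a $\QQ$-Cartier Weil divisor is Cartier at a Gorenstein terminal threefold point \cite[Lemma~5.1]{Kawamata88}.

\subsection{Notation}\label{not-w}
Let $(X,P)$ be an isolated singularity with a normal equation of depth $>1$. Give $t$ weight $1$. The initial form of the equation is the irreducible polynomial $x^2+y^3+z^5$. Hence the weights define a valuation $w$ on $\OOO_{X,P}$, which is the order along the exceptional divisor of the weighted blowup. Its log discrepancy is $15+10+6+1-30=2$.

We say that $g\in\OOO_{X,P}$ is \emph{transversal of order $k$} if $g=ct^k+g'$ with $c\in\CC^*$ and $w(g')>k$. A product of transversal functions is transversal, and the orders add.

\begin{lemma}\label{lem-trans}
In the notation of \textup{\ref{not-w}}, let $0\ne g\in\OOO_{X,P}$.
\begin{enumerate}
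\item If $(X,\frac13\dv g)$ is klt, then $g$ is transversal. If $(X,\dv g)$ is plt, then $g$ is transversal of order at most $1$.
\item If $g$ is transversal of order $1$, then it cuts out an \typ{E_8} singularity. Moreover, it is a local equation of the exceptional divisor at the successor of $P$.
\item Let $g$ be transversal of order $k\ge1$ and let $U$ be a neighborhood of $P$. Then for small $\varepsilon\ne0$ the surface $U\cap\{g=\varepsilon\}$ contains $k$ disjoint copies of the Milnor fiber of \typ{E_8}.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The log discrepancy of $w$ is $2$, so $w(g)<6$ in the first case and $w(g)<2$ in the second. The only monomials of weight $<6$ are powers of $t$.

(ii) We can solve $g=0$ for $t$ as a series in $x,y,z$ without constant term. Substituting it in \eqref{eq-normal} gives $x^2+y^3+z^5$ plus terms of higher weight, which defines \typ{E_8}. In the $t$-chart of the blowup, $g/t$ is a unit along the exceptional divisor.

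(iii) Let $F$ be the left side of \eqref{eq-normal}, and represent $g$ by a series with initial form $ct^k$. Put
\[
F_\lambda:=\lambda^{-30}F(\lambda^{15}x,\lambda^{10}y,\lambda^6z,\lambda t),\qquad
g_\lambda:=\lambda^{-k}g(\lambda^{15}x,\lambda^{10}y,\lambda^6z,\lambda t).
\]
On the ball of radius $2$ these are holomorphic for small $\lambda$, including $\lambda=0$. Let $\Sigma_\lambda$ be the surface $F_\lambda=g_\lambda-c=0$ in this ball. Then $\Sigma_0$ is given by $x^2+y^3+z^5=t^k-1=0$, so it has $k$ points of type \typ{E_8}. For small $\lambda\neq0$, the surface $\Sigma_\lambda$ is smooth and isomorphic to an open subset of $U\cap\{g=c\lambda^k\}$. It contains the Milnor fibers of the $k$ points.
\end{proof}

The next lemma is the well-known fact that \typ{E_8} is not a sandwiched singularity.

\begin{lemma}\label{lem-sand}
A birational map from a projective surface to $\PP^2$ is not regular at a point of type \typ{E_8}.
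\end{lemma}

\begin{proof}
Otherwise some smooth projective surface has a birational morphism to $\PP^2$ that contracts an \typ{E_8} configuration of $(-2)$-curves. Factor it into contractions of $(-1)$-curves, and stop just before the first of these eight curves is contracted. No intersection number among the eight curves has decreased, and one of them now has square $-1$. The fundamental cycle of \typ{E_8} has square $-2$ and all its coefficients are at least $2$. So its image has square at least $-2+4>0$. This is impossible for a contracted cycle.
\end{proof}

\begin{proposition}\label{prop-recognize}
Let $(X,P)$ be an isolated singularity with a normal equation $\phi$. Let $f\colon Y\to X$ be a projective morphism from a normal space that is an isomorphism over $X\setminus\{P\}$. Assume that $E=f^{-1}(P)$ is a prime divisor of discrepancy $1$, and that $f^*t$ cuts out an \typ{E_8} singularity at a point $Q\in E$. Then $s(\phi)>1$, $\ord_E=w$, and $(Y,Q)$ has the normal equation $\phi^{[-1]}$.
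\end{proposition}

\begin{proof}
Let $a,b,c\ge1$ be the orders of $x,y,z$ along $E$. Put $s:=s(\phi)$ and $\kappa:=\min(a/15,\,b/10,\,c/6)$. Since $t$ is a local equation of $E$ at $Q$, the functions
\[
\bar x=x/t^a,\qquad\bar y=y/t^b,\qquad\bar z=z/t^c
\]
are holomorphic at $Q$.

\emph{Step 1: $\kappa<s$.} Assume that $\kappa\ge s$, and make a base change $t=\tau^q$ with $qs\in\ZZ$. Then $x/t^{15s}$, $y/t^{10s}$, $z/t^{6s}$ are holomorphic near $Q$. They define a map to the family of surfaces over the $\tau$-disc with coefficients $t^{-ds}\phi_d$. This map is an open embedding on each fiber $\tau\ne0$. By the definition of $s$, the fiber $\tau=0$ of the target is a noncentral fiber of the semiuniversal deformation. So the Milnor fiber of $(E,Q)$ embeds in a Milnor fiber with $b_2\le7$. This contradicts \ref{facts}(a).

\emph{Step 2: $(a,b,c)=(15,10,6)$.} Since $\kappa<s$, every term $\phi_dm_d$ has order $>30\kappa$ along $E$. Let $F_0$ be the sum of those of $\bar x^2,\bar y^3,\bar z^5$ for which the corresponding number $2a,3b,5c$ equals $30\kappa$. It has at least two terms. Write \eqref{eq-normal} in the variables $\bar x,\bar y,\bar z,t$ and divide by $t^{30\kappa}$. We get a hypersurface $\bar X$ with central fiber $T=\{F_0=0\}$, and a morphism $\bar f\colon(Y,Q)\to\bar X$. The residue $3$-forms satisfy
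\[
\Omega_X=t^{e}\,\Omega_{\bar X},\qquad e:=a+b+c-30\kappa\ge\kappa>0 .
\]
A general point of $E$ goes to a point with $\bar x\bar y\bar z\ne0$, where $\bar X$ is smooth. So the Jacobian of $\bar f$ has order $1-e$ along $E$. As $e$ is a positive integer, $e=1$ and $\bar f$ is \'etale at a general point of $E$. Since $\bar f$ is injective off $E$, it induces a birational map $E\dashrightarrow T$, which is regular at $Q$.

If $F_0$ had only two terms, the normalization of $T$ would be $\CC^2$, contrary to Lemma \ref{lem-sand}. Hence $(a,b,c)=\kappa\,(15,10,6)$ and $\kappa=e=1$. Thus $s>1$, $\ord_E=w$, and $\bar X$ has the equation $\phi^{[-1]}$.

\emph{Step 3: $\bar f$ is an isomorphism at $Q$.} The form $\bar f^*\Omega_{\bar X}$ has no zeros near $Q$. By adjunction, $E\to T$ is crepant near $Q$. The surface $T$ has exactly eight crepant exceptional divisors, all over the origin, and these must be the eight lying over $Q$. So $Q$ maps to the origin and no curve through $Q$ is contracted. By Zariski's main theorem, $E\to T$ is an isomorphism at $Q$. Both $Y$ and $\bar X$ are flat over the $t$-disc, so the same holds for $\bar f$.
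\end{proof}

\begin{corollary}\label{cor-successor}
Let $P$ be a deep point. Every normal equation $\phi$ of $P$ has depth $>1$, and the germ $P'$ defined by $\phi^{[-1]}$ does not depend on $\phi$. Moreover, $\mu(P)=\mu(P')+240$.
\end{corollary}

\begin{proof}
Take the weighted blowup given by one normal equation of depth $>1$. The coordinate $t$ of any other normal equation cuts out a Du Val singularity, so it gives a plt pair. By Lemma \ref{lem-trans}(i) and (ii), it is a local equation of the exceptional divisor at the successor. The first assertion now follows from Proposition \ref{prop-recognize}.

For the second, choose $\phi$ with $\phi_{-4}=0$. Teissier's formula \cite[II, 1.2]{Teissier} gives $\mu(P)+8=\ord\Delta(\phi)$, and similarly for $P'$. Finally, $\Delta$ has degree $240$.
\end{proof}

\section{Case: fibers of dimension one}

In this section and the next two we prove Theorem \ref{th-local}.

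\begin{setup}\label{setup}
Let $f\colon X\to Z$ and $P$ be as in Theorem \ref{th-local}, with $\dim Z>0$. Put $o:=f(P)$. Since $X$ is $\QQ$-factorial and $f$ is extremal, there are two possibilities. Either all fibers have dimension at most one, or $E:=f^{-1}(o)_{\mathrm{red}}$ is a prime divisor. In the second case $f$ is birational or $Z$ is a curve.
\end{setup}

\subsection{Mori's invariants}\label{mori}
Let $C\subset X$ be an irreducible curve with ideal $I$. Let $I^{(n)}$ and $F^n\omega$ be the saturations of $I^n$ in $\OOO_X$ and of $I^n\omega_X$ in $\omega_X$. Put $\gr^1\OOO:=I/I^{(2)}$ and $\gr^n\omega:=F^n\omega/F^{n+1}\omega$.

Suppose that $C\simeq\PP^1$. Let $i_R(1)$ be the length at $R\in C$ of the cokernel of the natural map $\bigwedge^2\gr^1\OOO\otimes\Omega^1_C\to\gr^0\omega$. Then
\begin{equation}\label{eq-mori}
\sum_Ri_R(1)=2+\deg\gr^0\omega-\deg\gr^1\OOO,\qquad\deg\gr^0\omega\le K_X\cdot C .
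\end{equation}
At each singular point $R$ of $X$ one has $i_R(1)\ge1$. At a hypersurface point, $i_R(1)$ is the least order along $C$ of a partial derivative of the equation. See \cite[2.3, 2.15, 2.16]{Mori} and \cite[\S3]{MP08}. These facts are local and do not require $C$ to be contractible.

\begin{lemma}\label{lem-curve}
Let $C\subset X$ be an irreducible curve through $P$ such that $K_X\cdot C<0$ and $H^1(\OOO_X/I^{(2)})=0$. Then
\[
H^0(\OOO_X/I^{(2)})=\CC\qquad\text{and}\qquad h^1(\omega_X/F^2\omega)=2 .
\]
\end{lemma}

\begin{proof}
The assumption gives $H^1(\OOO_C)=H^1(\gr^1\OOO)=0$. So $C\simeq\PP^1$ and $\deg\gr^1\OOO\ge-2$. Also $\deg\gr^0\omega\le-1$. By \eqref{eq-mori}, $\sum i_R(1)\le3$.

At $P$ the equation of $X$ has the form $x^2+y^3+y\,g(z,t)+h(z,t)$ with $g\in\mm^4$ and $h\in\mm^5$. Hence $x^2+y^3$ has order at least $5$ along $C$. The order of $x^2$ is even, so $y$ has order at least $2$, and then $x$ has order at least $3$. All four partial derivatives therefore have order at least $3$. Thus $i_P(1)\ge3$.

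So equality holds throughout, and $P$ is the only singular point of $X$ on $C$. In particular $\omega_X$ is invertible along $C$. We get
\[
\gr^0\omega\simeq\OOO(-1),\qquad\gr^1\OOO\simeq\OOO(-1)^{\oplus2},\qquad\gr^1\omega\simeq\OOO(-2)^{\oplus2},
\]
and both assertions follow.
\end{proof}

\begin{proposition}\label{prop-curves}
In \textup{\ref{setup}}, the fiber $f^{-1}(o)$ has dimension two.
\end{proposition}

\begin{proof}
Assume that all fibers have dimension at most one. Then $R^1f_*$ is right exact on coherent sheaves. Let $C$ be a component of $f^{-1}(o)$ through $P$. Since $R^1f_*\OOO_X=0$, Lemma \ref{lem-curve} applies to $C$. It shows that $H^1(\omega_X/F^2\omega)$ is a two-dimensional quotient of $R^1f_*\omega_X$ annihilated by $\mm_o$. So $R^1f_*\omega_X$ needs at least two generators at $o$.

If $f$ is birational, then $R^1f_*\omega_X=0$. Otherwise $Z$ is a surface with Du Val singularities \cite[Th.~1.2.7]{MP08}. Then $R^1f_*\omega_X\simeq\omega_Z$ by \cite[Th.~2.1 and Prop.~7.6]{Kollar86}, applied to resolutions of $X$ and $Z$, and this sheaf is invertible. Both cases give a contradiction.
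\end{proof}

\section{Case: a divisor is contracted to a point}

From now on $E=f^{-1}(o)_{\mathrm{red}}$ is a prime divisor. It is Cartier at $P$. The first lemma covers both the birational case and the case where $Z$ is a curve.

\begin{lemma}\label{lem-klt}
The pair $(X,\frac13E)$ is klt at $P$. Consequently, a local equation of $E$ at $P$ is transversal.
\end{lemma}

\begin{proof}
Let $\pi\colon W\to X$ be a log resolution of $(X,E)$. For rational $0<c<1$, let $J_c$ be the multiplier ideal of $cE$, and put
\[
\omega_c:=\pi_*\omega_W(-\lfloor c\,\pi^*E\rfloor)\subset\omega_X .
\]
The sheaves $\OOO_X/J_c$ and $\omega_X/\omega_c$ are supported on subsets of $E$ of dimension at most one. Near $P$ we have $\omega_c=J_c\,\omega_X$.

We recall Koll\'ar's torsion-freeness theorem \cite[10.15]{Kollar95}. Let $g$ be a surjective morphism from $W$ to a projective variety. Let $L\sim_\QQ\Theta+M$ be a divisor, where $\Theta$ has simple normal crossing support and coefficients in $[0,1)$, and $M$ is $g$-semiample. Then every $R^ig_*\omega_W(L)$ is torsion free.

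The divisor $-E$ is $f$-semiample, so the theorem applies to $L=-\lfloor c\,\pi^*E\rfloor$, with $g=\pi$ and with $g=f\pi$. It follows that all $R^if_*\omega_c$ are torsion free, and likewise all $R^if_*\omega_X$. For $i=1$ these sheaves vanish at the generic point, so they are zero. Therefore
\begin{equation}\label{eq-van}
f_*\omega_X\to H^0(\omega_X/\omega_c)\ \text{ is surjective},\qquad H^1(\omega_X/\omega_c)=0 .
\end{equation}
Since $-K_X-cE$ is $f$-ample, Nadel vanishing gives $R^2f_*J_c=0$. Together with $R^1f_*\OOO_X=0$, this yields $H^1(\OOO_X/J_c)=0$.

Assume that $P$ lies in the non-klt locus of $(X,\frac13E)$. If it is an isolated point of this locus, then \eqref{eq-van} gives a section of $\omega_X$ near $E$ that does not vanish at $P$. This is impossible, because $K_X$ is negative on every curve in $E$ through $P$.

So the non-klt locus contains a curve $C\ni P$. The threefold $X$ is smooth at the generic point of $C$, and a boundary of multiplicity at most $1$ with coefficients $<1$ is klt there. Hence $E$ has multiplicity at least $4$ along $C$. Blowing up the generic point of $C$ shows that
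\[
J_{3/4}\subset I^{(2)},\qquad\omega_{3/4}\subset F^2\omega .
\]
The functor $H^1$ is right exact on sheaves with support of dimension at most one. So $H^1(\OOO_X/I^{(2)})=H^1(\omega_X/F^2\omega)=0$, contrary to Lemma \ref{lem-curve}.

The last assertion follows from Lemma \ref{lem-trans}(i).
\end{proof}

\begin{proposition}\label{prop-div}
If $f$ is birational, then case \textup{(ii)} of Theorem \textup{\ref{th-local}} holds.
\end{proposition}

\begin{proof}
We work over the germ $(Z,o)$. Let $r$ be its index, and write $K_X=f^*K_Z+aE$. Then $ra$ is a positive integer.

Kawakita \cite{Kawakita} proved that, for a terminal threefold divisorial contraction to a point, a general member $D\in|{-}K_X|$ has only Du Val singularities. Put $D_Z:=f(D)$. Then
\[
K_X+D=f^*(K_Z+D_Z),\qquad f^*D_Z=D+aE .
\]
By inversion of adjunction $(X,D)$ is plt, hence so is $(Z,D_Z)$. Thus $D_Z$ is Du Val or smooth, and the same holds for its preimage $D^\sharp$ on the index-one cover of $Z$.

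Let $h$ be a semi-invariant equation of $D^\sharp$. Its character is faithful, because $D_Z$ has Cartier index $r$. So $h^r$ is a function on $Z$ whose Milnor fiber is isomorphic to the Milnor fiber of $D^\sharp$.

The divisor of $f^*(h^r)$ is $rD+raE$. By Lemmas \ref{lem-trans}(i) and \ref{lem-klt}, this function is transversal at $P$ of order
\[
k=r\,w(D)+ra\,w(E)\ge1 .
\]
Since $f$ is an isomorphism off $E$, Lemma \ref{lem-trans}(iii) shows that the root lattice of $D^\sharp$ contains $E_8^{\oplus k}$. A unimodular sublattice is an orthogonal summand, and the root lattice of a Du Val point is indecomposable. Hence $k=1$ and $D^\sharp$ is of type \typ{E_8}. The binary icosahedral group is a maximal finite subgroup of $\mathrm{SL}_2(\CC)$, and $D_Z$ is Du Val. So $r=1$.

Now $k=1$ gives $a=1$, and $f^*h$ is transversal of order $1$. Thus $h$ cuts out \typ{E_8} both on $(Z,o)$ and on $(X,P)$. Choose a normal equation of $(Z,o)$ with $t=h$ and apply Proposition \ref{prop-recognize}. It shows that $o$ is deep, that $P$ is its successor, and that $\ord_E$ is the valuation of the weighted blowup of $o$. Since $-E$ is $f$-ample, $f$ is this blowup.
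\end{proof}

\section{Case: del Pezzo fibrations}

In this section we finish the proof of Theorem \ref{th-local}. The fiber through $P$ is allowed to be non-normal and to contain non-Gorenstein points of $X$.

\begin{setup}
In \ref{setup}, let $Z$ be a curve and let $t$ be a local coordinate at $o$. At $P$, the function $t$ is a unit times a power of the equation of $E$. By Lemma \ref{lem-klt} it is transversal of some order $k\ge1$. By Lemma \ref{lem-trans}(iii), the second homology of a nearby fiber contains $E_8^{\oplus k}$. That fiber is a del Pezzo surface, so $k=1$ and its degree is $1$. Hence the fiber $f^*(o)=E$ is reduced, and it has an \typ{E_8} point at $P$ by Lemma \ref{lem-trans}(ii).

Let $E'$ be the normalization of $E$ and let $L$ be the pullback of $-K_X$ to $E'$. Then $L$ is ample and $L^2=1$.
\end{setup}

\begin{lemma}\label{lem-degree}
Every irreducible curve $C\subset E'$ through $P$ satisfies $L\cdot C\ge1$.
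\end{lemma}

\begin{proof}
Let $\hat C$ be the proper transform of $C$ on the minimal resolution $\hat E$ of $E'$. By adjunction, $K_{\hat E}+\Gamma\equiv-L$, where $\Gamma$ is effective and lies over the singular locus of $E$. Since $P$ is an isolated singular point of $E$, the curve $\hat C$ is not a component of $\Gamma$. So $K_{\hat E}\cdot\hat C<0$, and the genus formula gives $\hat C^2\ge-1$.

Let $A$ be the cycle supported over $P$ such that $\hat C+A$ is orthogonal to the eight exceptional curves. It is nonzero, and it is integral because $E_8$ is unimodular. Hence $(\hat C+A)^2=\hat C^2-A^2\ge1$. The Hodge index theorem gives $L\cdot C=L\cdot(\hat C+A)\ge1$.
\end{proof}

Let $R_m$ be the stalk of $f_*\OOO_X(-mK_X)$ at $o$. For $m=1,2,3$ it is free of rank $2,4,7$ respectively. Trivialize $K_X$ at $P$. Since $E$ is integral, $\bar R_m:=R_m/tR_m$ embeds in $\OOO_{E,P}$. So the valuation $\nu$ of \ref{facts}(c) is defined on $\bar R_m$.

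\begin{lemma}\label{lem-values}
The sets of values of $\nu$ on the nonzero elements of $\bar R_1$, $\bar R_2$, $\bar R_3$ are
\[
\{0,6\},\qquad\{0,6,10,12\},\qquad\{0,6,10,12,15,16,18\} .
\]
\end{lemma}

\begin{proof}
Choose $0\ne\sigma\in\bar R_1$ vanishing at $P$, and let $D$ be its divisor on $E'$. Since $L\cdot D=1$, Lemma \ref{lem-degree} shows that $D$ is a prime divisor.

For $0\neq\xi\in\bar R_m$, write $\dv\xi=iD+D'$, where $D'$ does not contain $D$. Put $j:=\nu(\xi/\sigma^i)$. Then $D\cdot D'=m-i$, so \eqref{eq-int} gives
\begin{equation}\label{eq-ij}
0\le i\le m,\qquad j\le30(m-i)/\nu(\sigma),\qquad\nu(\xi)=i\,\nu(\sigma)+j .
\end{equation}
Filter $\bar R_m$ by $i$. For $m\le3$ we have $j\le15$. So by \ref{facts}(c), the dimension of the $i$th graded piece is at most the number of values of $j$ allowed by \eqref{eq-ij}.

If $\nu(\sigma)\ge10$, this gives $\dim\bar R_3\le2+2+1+1=6$, a contradiction. Hence $\nu(\sigma)=6$. Now \eqref{eq-ij} shows that the values of $\nu$ lie in the three listed sets. These sets have $2$, $4$ and $7$ elements, so by \ref{facts}(c) every value is attained.
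\end{proof}

\begin{proposition}\label{prop-dp}
Case \textup{(iii)} of Theorem \textup{\ref{th-local}} holds.
\end{proposition}

\begin{proof}
Choose $u,z\in R_1$, $y\in R_2$ and $x\in R_3$ on which $\nu$ takes the values $0$, $6$, $10$ and $15$. The monomials in $u,z,y,x$ of a given degree $m\le3$ have distinct values, so they form a basis of $R_m$. Therefore these four sections embed the generic fiber in $\PP(1,1,2,3)$ as a sextic $G=0$. We scale $G$ so that its coefficients lie in $\CC\{t\}$ and $G_0:=G|_{t=0}$ is nonzero.

Trivialize $-K_X$ by $u$. Then $x,y,z,t$ generate the maximal ideal of $P$ and embed $(X,P)$ in $\CC^4$. Let $F$ be its equation. The initial form of $F_0:=F|_{t=0}$ is $\alpha x^2+\beta y^3+\gamma z^5$ with $\alpha\beta\gamma\ne0$. We have $G=UF$ for some holomorphic $U$.

We claim that $U$ is a unit. Each monomial $x^iy^jz^l$ of $G_0$ satisfies $3i+2j+l\le6$. So it has weight at most $36$, with equality only for $z^6$. If $U$ were not a unit, all terms of $G_0$ would have weight at least $36$. Then $F_0$ would divide $z^6$, which is false. Thus $G$ is a local equation of $X$.

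It remains to put $G$ in normal form. Completing the square and the cube, and rescaling $x$ and $y$ by units, we get
\[
G=x^2+y^3+a_4(z,u)\,y+a_6(z,u).
\]
Modulo $t$, the form $a_4$ is divisible by $z^4$, and $a_6=z^5(\gamma u+\gamma'z)$. By Hensel's lemma the last factor lifts to a linear factor of $a_6$ over $\CC\{t\}$. We take it as the new $u$, so that the term $z^6$ disappears. Translating $z$ by a multiple of $tu$ removes the term $z^4u^2$. Rescaling $z$ by a unit makes the coefficient of $z^5u$ equal to $1$. These changes are defined over $\CC\{t\}$ and fix $P$. The result is a normal equation of $(X,P)$ that defines the generic fiber.
\end{proof}

Propositions \ref{prop-curves}, \ref{prop-div} and \ref{prop-dp} together prove Theorem \ref{th-local}.

\section{Deep points on uniruled threefolds}

In this section we prove Theorems \ref{th-global} and \ref{th-bounded}.

\begin{proof}[Proof of Theorem \textup{\ref{th-global}}]
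The $\QQ$-factorial terminal Fano threefolds of Picard number one form a bounded family \cite{Kawamata92}. Let $N_0$ bound the Milnor numbers of their Gorenstein points.

Assume (i). Compactify an affine neighborhood of $P$ and resolve all singularities other than $P$. Since $P$ is factorial, we get a projective $\QQ$-factorial terminal threefold. It is uniruled, so its minimal model program ends with a Mori fiber space.

Follow the deep point through this program. By Theorem \ref{th-local}, each birational step is either an isomorphism near the point, or maps it to a deep point of which it is the successor. So the Mori fiber space contains a deep point $P^*$, and $P$ is obtained from $P^*$ by passing $l\ge0$ times to the successor.

By Corollary \ref{cor-successor}, $\mu(P^*)\ge\mu(P)>N_0$. Hence the base is not a point, and case (iii) of Theorem \ref{th-local} holds at $P^*$. Let $\phi$ be the normal equation given there. By Corollary \ref{cor-successor}, $\phi^{[-l]}$ is a normal equation of $P$, and it defines the same surface. This proves (ii).

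Conversely, assume (ii). Let $G$ be a sextic equation of $S$ over $\CC(Z)$. The homogenization of \eqref{eq-normal} equals $c\,(G\circ g)$, where $c\in\KK^*$ and $g$ is a graded change of coordinates over $\KK$. The group of graded changes of coordinates is open in an affine space, and $\CC(Z)$ is $t$-adically dense in $\KK$. So we can write $g=g'g''$ and $c=c'c''$, where $g',c'$ are defined over $\CC(Z)$, while $g'',c''$ are holomorphic and congruent to the identity modulo $t$. The equation $c'(G\circ g')=0$ defines a threefold birational to $V$ on which $(X,P)$ occurs.
\end{proof}

We use the following classical fact \cite{Iskovskikh}. Let $S$ be a del Pezzo surface of degree $1$ and Picard number $1$ over a field of characteristic zero. Then $S$ is not birational to a conic bundle, and every birational map from $S$ to a del Pezzo surface is an isomorphism.

\begin{proposition}[cf.\ {\cite[Cor.~6.4]{CS}}]\label{prop-bounded}
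There is a constant $N_1$ with the following property. Let $X\to Z$ be a Mori fiber space over a curve whose generic fiber $S$ is a del Pezzo surface of degree $1$. If $X$ is not rigid, then $Z\simeq\PP^1$ and $S$ has an equation
\[
x^2+y^3+a_4(z,u)\,y+a_6(z,u)=0
\]
whose coefficients are polynomials of degree at most $N_1$ in a coordinate $t$ on $\PP^1$.
\end{proposition}

\begin{proof}
Take a birational map from $X$ to a Mori fiber space that is not an isomorphism on generic fibers. Factor it into Sarkisov links \cite{Corti}. By the fact just recalled, a link over $Z$ is an isomorphism on generic fibers. So some link is over a point. Replacing $X$ by the source of the first such link does not change $S$. Then $X$ is isomorphic in codimension one to a terminal threefold $T$ with $-K_T$ nef and big; see \cite{Corti} and \cite[\S3]{BLZ}. In particular $Z\simeq\PP^1$.

The anticanonical model $\bar T$ of $T$ is a canonical Fano threefold, and these form a bounded family \cite{KMMT}. So there is a fixed $m$ such that $|{-}mK_{\bar T}|$ embeds $\bar T$ with bounded degree in a fixed projective space $\PP^M$. The map $X\dashrightarrow\bar T$ is given by $|{-}mK_X|$. Hence the image of a general fiber has degree at most $m^2K_S^2=m^2$. Therefore the graphs of the maps $\bar T\dashrightarrow\PP^1$ have bounded degree in $\PP^M\times\PP^1$. They are the members of an algebraic family over a base $U$ of finite type, taken at the points of some subset $U_0\subset U$.

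By Noetherian induction we may assume that $U$ is irreducible and $U_0$ is dense, and it suffices to find a bound over a dense open subset of $U$. Let $k$ be the algebraic closure of $\CC(U)$. The generic graph defines a surface over $k(t)$. It is geometrically rational, since rationality of surfaces is a deformation invariant. So it is birational over $k(t)$ to a surface $S_0$ that is a del Pezzo surface or a conic bundle.

These data spread out over a finite cover of a dense open subset of $U$. Specializing them over a point of $U_0$ gives a del Pezzo surface or a conic bundle birational to the corresponding $S$. So this specialization is isomorphic to $S$, and $S_0$ is a del Pezzo surface of degree $1$. An equation of $S_0$ with coefficients in $k[t]$ now specializes to the required equations.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{th-bounded}}]
(i) If $\mu\le N_0$, then by finite determinacy we can truncate a normal equation at a bounded degree. So assume that $\mu>N_0$. Theorem \ref{th-global} gives a normal equation $\phi$ with $S_\phi\simeq S_\KK$, and Proposition \ref{prop-bounded} applies to $S$. We may take for the local coordinate $t$ a global coordinate on $\PP^1$.

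The isomorphism $S_\phi\simeq S_\KK$ is a graded change of coordinates. Since both equations are in Weierstrass form, it is linear in $(z,u)$ and rescales $x$ and $y$. So it takes $u$ to a simple linear factor of $a_6$ over $\KK$. The corresponding root of $a_6$ is an algebraic function of $t$ of bounded degree.

Starting from the equation in Proposition \ref{prop-bounded}, move this root to $z=\infty$. Then translate $z$ to remove the term $z^4$. If $b$ is the coefficient of $z^5$, the substitution $(x,y,z)\mapsto(b^3x,b^2y,bz)$ brings the equation to the form \eqref{eq-normal}. Its coefficients $\psi_d$ are algebraic functions of bounded degree.

The equations $\phi$ and $\psi$ have the same hyperplane $u=0$, and neither has a term $z^4$. So they differ by a substitution $(x,y,z)\mapsto(\alpha x,\beta y,\gamma z)$ with $\alpha^2=\beta^3=\gamma^5$. Then $(\alpha,\beta,\gamma)=(\lambda^{15},\lambda^{10},\lambda^6)$ for $\lambda=\beta\gamma/\alpha$. After replacing $\lambda$ by its inverse if necessary, $\phi_d=\lambda^d\psi_d$. Write $\lambda$ as $t^k$ times a unit. Rescaling by the unit does not change the germ, so $\psi^{[k]}$ is a normal equation of $(X,P)$.

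(ii) For any normal equation $\phi$, put $l:=\lceil s(\phi)\rceil-1$. By Corollary \ref{cor-successor}, $l$ is the number of successors one must take to reach a point $P_0$ that is not deep. So it does not depend on $\phi$, and
\[
\mu=240\,l+\mu(P_0)\le240\,s(\phi)+\mu(P_0).
\]
The point $P_0$ has the normal equation $\psi^{[k-l]}$, whose depth lies in $(0,1]$. The orders of the nonzero $\psi_d$ are bounded, so $|k-l|$ is bounded. Hence the equation of $P_0$ is an algebraic function of bounded degree. Its Milnor number is the local degree of its gradient, which is bounded by B\'ezout's theorem.
\end{proof}

\section{Examples}

In this section we prove Theorem \ref{th-example} and its companions, Corollaries \ref{cor-brieskorn} and \ref{cor-link}.

\begin{example}\label{ex-rc}
A Gorenstein terminal threefold point is the total space of a one-parameter deformation of a Du Val singularity. By finite determinacy, it is induced from the semiuniversal deformation by a polynomial map. The affine hypersurface so obtained is fibered in rational surfaces over the line, so it is rationally connected \cite{GHS}. A point of type \typ{cA} has a polynomial equation $xy=g(z,t)$, and this hypersurface is rational.
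\end{example}

\subsection{A test for factoriality}\label{test}
Let $(X,P)$ be an isolated threefold hypersurface singularity. Its class group embeds in $H^2(M,\ZZ)$, where $M$ is the link, because $H^1(X\setminus\{P\},\OOO)=0$. The link is simply connected, so this group is free. Its rank is the dimension of the fixed space of the monodromy. Hence $(X,P)$ is factorial if $1$ is not an eigenvalue of the monodromy. We compute eigenvalues by the Thom--Sebastiani theorem and the Newton polygon formulas \cite{AGV}.

\begin{proof}[Proof of Theorem \textup{\ref{th-example}}]
Let $n\ge32$. The given equation is a normal equation of depth $19/18$. The curve $z^5+z^2t^{19}+t^n=0$ is nondegenerate, and its Newton polygon has vertices $(5,0)$, $(2,19)$, $(0,n)$. So its Milnor number is $n+91$, and each of its monodromy eigenvalues has order dividing $95$ or $2n$.

The eigenvalues of $x^2+y^3$ are the two primitive sixth roots of unity. Hence the threefold point is deep with $\mu=2n+182$, and it is factorial if $3\nmid n$. For large $n$ it violates Theorem \ref{th-bounded}(ii). So every uniruled threefold on which it occurs is rigid.
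\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor-brieskorn}}]
(i) The hypersurface $x^2+y^3+z^5+t^n=0$ is rationally connected by Example \ref{ex-rc}, and $\CC^*$ acts on it. So it is birational to the product of $\PP^1$ and a rational surface.

(ii) Let $\phi$ be a member of $\mathcal F_n$. The twist $\phi^{[-n/30]}$ is holomorphic, and at $t=0$ it defines the smooth surface $x^2+y^3+z^5+1=0$. So this arc in $\mathfrak h/W$ lifts to $\mathfrak h$, and hence so does $\phi$. Truncating the lift of $\phi$ at a high order does not change the germ. We obtain a del Pezzo surface of degree $1$ over $\CC(t)$ whose Picard group has trivial Galois action. Such a surface is rational over $\CC(t)$.

(iii) Every member is deep. Each monodromy eigenvalue is the product of a primitive $30$th root of unity and an $n$th root of unity. So every member is factorial by \ref{test}.

Every member has $\mu=8(n-1)$ and is determined by its $(\mu+1)$-jet. For fixed $n$, only finitely many $k$ can appear in Theorem \ref{th-bounded}(i). So the members that occur on rational threefolds are all isomorphic to germs in a constructible family of jets whose dimension is bounded independently of $n$. It therefore suffices to show that each isomorphism class has codimension at least $6n/5-15$ in $\mathcal F_n$.

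Let $F$ be a member and let $A$ be its Milnor algebra. The tangent space at $F$ to its isomorphism class maps to zero in $A/(F)$. Give $t$ the weight $30/n$. Then $F$ is semi-quasihomogeneous of weight $30$. The monomials $t^jm_d$ with $d>0$ and $j\le n-2$ form a basis of $A$ compatible with the weight filtration \cite{AGV}.

For each of the seven values $0<d<30$, at least $n/5-2$ of the monomials that are varied in $\mathcal F_n$ have weight $<36$. Modulo terms of weight $\ge36$, the ideal $(F)$ is spanned by the $t^jF$ with $j<n/5$. So the map from the tangent space of $\mathcal F_n$ to $A/(F)$ has rank at least
\[
7(n/5-2)-(n/5+1)=6n/5-15 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor-link}}]
Let $M$ be the link of a singularity $(X,P)$ from Theorem \ref{th-example}. By Example \ref{ex-rc} and resolution of singularities, it lies in a smooth projective rationally connected threefold.

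Assume that a neighborhood of $M$ embeds in a smooth projective rational threefold $V$. Since $V$ is simply connected, $M$ bounds a strictly pseudoconvex domain in $V$. By the Hartogs theorem, the Remmert reduction of this domain is the neighborhood of $P$ bounded by $M$. So there is a modification $\pi\colon V\to V'$ onto a Moishezon space whose only singular point is $(X,P)$.

Let $H$ be an ample divisor on $V$. Since $P$ is factorial, $H':=\pi_*H$ is Cartier. By the negativity lemma, $\pi^*H'$ is the sum of $H$ and an effective exceptional divisor. So $\pi^*H'$ is nef, and it is big on every subvariety not contained in $\pi^{-1}(P)$. By the Nakai--Moishezon criterion, $H'$ is ample. Thus $V'$ is a projective rational threefold on which $(X,P)$ occurs, contrary to Theorem \ref{th-example}.
\end{proof}

\begin{thebibliography}{KMMT00}

\bibitem[AGV]{AGV}
V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko.
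\emph{Singularities of differentiable maps}, I, II.
Birkh\"auser, 1985 and 1988.

\bibitem[BCO06]{BCO}
F. Bogomolov, P. Cascini and B. de Oliveira.
Singularities on complete algebraic varieties.
\emph{Cent. Eur. J. Math.}, 4:194--208, 2006.

\bibitem[BLZ21]{BLZ}
J. Blanc, S. Lamy and S. Zimmermann.
Quotients of higher-dimensional Cremona groups.
\emph{Acta Math.}, 226:211--318, 2021.

\bibitem[CG00]{CG}
C. Ciliberto and S. Greco.
On normal surface singularities and a problem of Enriques.
\emph{Comm. Algebra}, 28:5891--5913, 2000.

\bibitem[Che13]{Chen}
J.~A. Chen.
Explicit resolution of three dimensional terminal singularities.
arXiv:1310.6445.

\bibitem[Cor95]{Corti}
A. Corti.
Factoring birational maps of threefolds after Sarkisov.
\emph{J. Algebraic Geom.}, 4:223--254, 1995.

\bibitem[CS09]{CS}
S.~R. Choi and V.~V. Shokurov.
Geography of log models: theory and applications.
arXiv:0909.0288.

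\bibitem[GHS03]{GHS}
T. Graber, J. Harris and J. Starr.
Families of rationally connected varieties.
\emph{J. Amer. Math. Soc.}, 16:57--67, 2003.

\bibitem[Isk96]{Iskovskikh}
V.~A. Iskovskikh.
Factorization of birational maps of rational surfaces from the viewpoint of Mori theory.
\emph{Russian Math. Surveys}, 51:585--652, 1996.

\bibitem[Kaw88]{Kawamata88}
Y. Kawamata.
Crepant blowing-up of $3$-dimensional canonical singularities and its application to degenerations of surfaces.
\emph{Ann. of Math. (2)}, 127:93--163, 1988.

\bibitem[Kaw92]{Kawamata92}
Y. Kawamata.
Boundedness of $\mathbf Q$-Fano threefolds.
\emph{Contemp. Math.}, 131, Part 3:439--445, 1992.

\bibitem[KM92]{KM}
J. Koll\'ar and S. Mori.
Classification of three-dimensional flips.
\emph{J. Amer. Math. Soc.}, 5:533--703, 1992.

\bibitem[KMMT00]{KMMT}
J. Koll\'ar, Y. Miyaoka, S. Mori and H. Takagi.
Boundedness of canonical $\mathbf Q$-Fano $3$-folds.
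\emph{Proc. Japan Acad. Ser. A}, 76:73--77, 2000.

\bibitem[Kol86]{Kollar86}
J. Koll\'ar.
Higher direct images of dualizing sheaves, I.
\emph{Ann. of Math. (2)}, 123:11--42, 1986.

\bibitem[Kol95]{Kollar95}
J. Koll\'ar.
\emph{Shafarevich maps and automorphic forms}.
Princeton Univ. Press, 1995.

\bibitem[Kwk05]{Kawakita}
M. Kawakita.
Three-fold divisorial contractions to singularities of higher indices.
\emph{Duke Math. J.}, 130:57--126, 2005.

\bibitem[MK81]{MK}
N. Mohan Kumar.
Rational double points on a rational surface.
\emph{Invent. Math.}, 65:251--268, 1981.

\bibitem[Mor88]{Mori}
S. Mori.
Flip theorem and the existence of minimal models for $3$-folds.
\emph{J. Amer. Math. Soc.}, 1:117--253, 1988.

\bibitem[MP08]{MP08}
S. Mori and Y. Prokhorov.
On $\mathbf Q$-conic bundles.
\emph{Publ. Res. Inst. Math. Sci.}, 44:315--369, 2008.

\bibitem[MP11]{MP11}
S. Mori and Y. Prokhorov.
Threefold extremal contractions of type (IA).
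\emph{Kyoto J. Math.}, 51:393--438, 2011.

\bibitem[Puk98]{Pukhlikov}
A.~V. Pukhlikov.
Birational automorphisms of algebraic threefolds with a pencil of del Pezzo surfaces.
\emph{Izv. Math.}, 62:115--155, 1998.

\bibitem[Slo80]{Slodowy}
P. Slodowy.
\emph{Simple singularities and simple algebraic groups}.
Lecture Notes in Math. 815, Springer, 1980.

\bibitem[Tei73]{Teissier}
B. Teissier.
Cycles \'evanescents, sections planes et conditions de Whitney.
\emph{Ast\'erisque}, 7--8:285--362, 1973.

\end{thebibliography}

\end{document}
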